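# Normalized Nash blowups resolve surfaces in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every algebraic surface over an algebraically closed field is desingularized by finitely many normalized Nash blowups. Spivakovsky proved this in characteristic zero. In positive characteristic the problem was open, and the answer was known for toric surfaces. The main step shows that the normalized Nash blowup of a sandwiched surface creates no new characteristic divisors.

## 1. Introduction

The Nash blowup of a variety $X$ is the closure of the graph of its Gauss map. Write $NX$ for its normalization. The question whether iterating $N$ resolves singularities goes back to Semple, Nash and González-Sprinberg. The main known results are the following.

* In characteristic zero the answer is yes for surfaces. González-Sprinberg treated toric surfaces [GS]. Hironaka reduced the general case to sandwiched singularities, meaning those that birationally dominate a smooth surface [Hi]. Spivakovsky completed the proof [Sp].
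* In characteristic $p>0$, Duarte and Núñez-Betancourt showed that the Nash blowup of a singular normal variety is never an isomorphism [DN]. With Jeffries they proved termination for toric surfaces [DJN].
* In dimension at least four the answer is no in every characteristic, by Castillo, Duarte, Leyton-Álvarez and Liendo [C1].

The case of surfaces in positive characteristic is listed as open in [C2, §4]. We settle it.

**Theorem A.** *Let $X$ be an integral surface over an algebraically closed field $k$ of any characteristic. Then $N^iX$ is smooth for some $i$.*

The proof does not use Spivakovsky's theorem, so it also reproves that result. We do not address non-normalized Nash blowups or threefolds.

**The method.** Our starting point is an idea of Nagy and Némethi [NN] from Lipschitz geometry. On an exceptional curve of multiplicity one, they identify the inner rate with the first order at which a function has a zero that can be moved along the curve. For higher multiplicity they adjoin a root of a generic linear function and decompose functions into eigencomponents. They also show that the answer can jump because of a critical point of a pencil on a nearby exceptional curve.

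We move zeros in the same way to control the base points of polar curves. Lemma 3 is their multiplicity-one formula, made pointwise and characteristic-free. Their cyclic cover can be inseparable in characteristic $p$. We use instead the local equation of an exceptional curve, and decompose into partial fractions and monomials. Critical points of pencils do produce base points (Lemma 10), but these are too simple to create new Puiseux pairs. No theorem of [NN] is assumed.

**Quoted results.** For an integer $a$, we write $a\equiv0$ if $a=0$ in $k$. A *modification* of a smooth surface germ is a normal scheme, projective and birational over it. We identify its exceptional curves with their valuations, and write $\Xi(X)$ for the set of these. We use three results.

* **(R1)** Every surface has a smooth projective birational model (Abhyankar; see [L2]).
* **(R2)** Theorem A holds for normal toric surfaces ([GS], [DJN, Theorem 2.5]).
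* **(R3)** Every finite set of exceptional divisors over a smooth surface germ is $\Xi(X)$ for a unique modification $X$. Moreover $X$ dominates $X'$ if and only if $\Xi(X)\supset\Xi(X')$. On a regular modification, a line bundle of nonnegative degree on all exceptional curves has $H^1=0$. See [ZS, Appendix 5] and [L1, Theorem 12.1].

By the Plücker embedding, $NX$ is the normalized blowup of the rank-one module generated by the forms $dg\wedge dh$ with $g,h\in\mathcal O_X$. Its formation commutes with étale base change.

## 2. Reduction to sandwiched singularities

Let $X_0$ be a normal surface with function field $K$, and put $X_{i+1}=NX_i$. Let $x_i\in X_i$ be closed points with $x_{i+1}\mapsto x_i$, and let $R_i$ be their local rings. The next lemma is Hironaka's in characteristic zero.

**Lemma 1.** *Suppose all $R_i$ are singular, and let $S$ be a smooth projective model of $K$. Then $R_i$ dominates a point of $S$ for large $i$.*

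*Proof.* Suppose not. By Zariski's main theorem, for each $i$ some curve of $S$ has center $x_i$. Only finitely many curves of $S$ have center $x_0$. So one divisorial valuation $v$ dominates every $R_i$.

The submodules of $\Omega^2_{\mathcal O_v}$ generated by the $\Omega^2_{R_i}$ increase, hence stabilize. After renumbering, they are all generated by one form $dx\wedge dy$, with $x,y$ in the maximal ideal of $R_0$. The $R_{i+1}$-module generated by $\Omega^2_{R_i}$ in $\Omega_K^2$ is principal. Since $v$ dominates $R_{i+1}$, the form $dx\wedge dy$ generates it. Thus $\partial_x$ and $\partial_y$ map $R_i$ into $R_{i+1}$. They therefore preserve the normal local ring $R=\bigcup R_i$.

The Hasse derivatives in $x,y$ also preserve $R$. This is clear in characteristic zero. In characteristic $p$, write $h\in R$ as $\sum_{0\le a,b<p}h_{ab}^p x^ay^b$ with $h_{ab}\in K$. Applying the operators $\partial_x^a\partial_y^b$ in descending order gives $h_{ab}^p\in R$. By normality $h_{ab}\in R$. Iterating, $R=R^{p^j}[x,y]$ for all $j$, which proves the assertion.

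Taylor expansion now gives a local homomorphism $T:R\to k[[x,y]]$ fixing $x$ and $y$. Let $R'\subset R_0$ be the local ring, dominated by $R_0$, of the normalization of $k[x,y]$ in $K$. Then $T$ maps the two-dimensional domain $\widehat{R'}$ onto $k[[x,y]]$, hence isomorphically. If $g/h\in R$ with $g,h\in R'$, then $g\in h\widehat{R'}\cap R'=hR'$. So $R=R_0=R'$ is regular, a contradiction. ∎

## 3. Sandwiched surfaces and the proof of Theorem A

### Characteristic divisors

Fix a smooth surface germ with closed point $o$, and mark a smooth branch through $o$. For a point $P$ equal or infinitely near to $o$, let $A_P$ be its completed local ring. We base change to $A_o$ when convenient, and use continuous differentials.

A point is *free* if it lies on exactly one component of the total transform of the marked branch. It is *satellite* if it lies on two. A *satellite divisor* is the curve obtained by blowing up a satellite point. A *level point* is either $o$ or a free point of a satellite divisor.

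A satellite divisor is *characteristic* for a modification $X$ if some $\xi\in\Xi(X)$ is centered at one of its free points. The characteristic divisors form a finite set $\operatorname{Ch}(X)$.

**Theorem B.** $\operatorname{Ch}(NX)=\operatorname{Ch}(X)$.

At a free point $P$, *coordinates* $(t,s)$ are regular parameters such that $t=0$ is the distinguished component. A *parameter* is a member of a coordinate pair. So a parameter is either a unit times $t$, or an equation of a smooth branch transversal to $t=0$. An element is *split* if it is a unit times a product of parameters, with negative powers of $t$ allowed. Since $A_P$ modulo a parameter is a discrete valuation ring,

$$\text{an ideal containing a parameter is generated by split elements.}\tag{1}$$

By (R3), $A_P$ dominates a point of $X$ exactly when no $\xi\in\Xi(X)$ is centered at $P$. In that case let $\mathcal D_P(X)\subset\Omega_{A_P}$ be the module generated by the differentials of the functions on $X$ at that point. Put $J_P(X)=\mathcal D_P(X)\wedge\mathcal D_P(X)$. Then $A_P$ dominates a point of $NX$ exactly when $J_P(X)$ is principal.

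**Proposition 2.** *Let $P$ be a level point at which no $\xi\in\Xi(X)$ is centered.*

1. *$\mathcal D_P(X)$ is generated by forms $\alpha\,d\pi$, with $\alpha$ split and $\pi$ a parameter.*
2. *$J_P(X)$ is generated by split multiples of a generator of $\Omega^2_{A_P}$.*
3. *If $P$ lies on a satellite divisor $w\notin\operatorname{Ch}(X)$, then $J_P(X)$ is principal.*

Part 3 says that no member of $\Xi(NX)$ is centered at a free point of such a $w$. Since $\Xi(NX)\supset\Xi(X)$, it implies Theorem B. We prove the proposition in §§4–6.

### An affine chart

Let $P$ be a free point at which no member of $\Xi=\Xi(X)$ is centered. Blow up all points preceding $P$ and all centers of members of $\Xi$. This gives a regular modification $Y$ that dominates $X$ and contains $P$.

For each $\xi\in\Xi$ choose a *curvette*: a smooth branch on $Y$ transversal to $\xi$ at a general point. Let $C$ be the union of the curvettes, and let $f\in A_o$ be an equation of its image. The divisor $C$ is Cartier and ample on $X$. So $X\setminus C$ is affine, with ring

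$$B=\{h\in A_o[1/f]:\ \xi(h)\ge0\text{ for all }\xi\in\Xi\}=\Gamma(Y\setminus C,\mathcal O_Y).\tag{2}$$

For $W\subset A_P$, let $\mathcal D(W)$ be the $A_P$-module generated by $dW$. Then $\mathcal D_P(X)=\mathcal D(B)$.

**Lemma 3.** *Suppose $A_o=k[[t,s]]$ and $A_P=k[[t,r]]$, where $r=s/t^n$ and $n\geq1$. Then $J_P(X)$ is principal.*

*Proof.* Let $q\le n$ be the largest integer with $B\subset k[[t]]+t^qA_P$. Since $k[[t]]\subset B$, there is $h=t^qg(t,r)\in B$ such that $g(0,r)$ has finite order $d\ge1$.

Write $h=Gh_1$, where $G\in k[[t]][s]$ is the product of the Weierstrass factors of the numerator of $h$ whose strict transforms contain $P$. Then $h_1$ is a power of $t$ times a unit of $A_P$, and $G\in t^{nd}(r^d+tA_P)$ has degree $d$.

No $\xi\in\Xi$ is centered at $P$, so $\xi(s)\le n\xi(t)$. Hence $\xi(G)=d\,\xi(s)\le\xi(st^{n(d-1)})$. By (2), $st^{n(d-1)}h_1\in B$. This function is $t^qr$ times a unit. Therefore $\mathcal D_P(X)$ is generated by $dt$ and $t^qdr$. ∎

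### Proof of Theorem A, assuming Theorem B

After one step the surface is normal, so it has finitely many singular points. If the process never ends, König's lemma gives singular local rings $R_i$ as in §2. By (R1) and Lemma 1 we may assume that the $X_i$ are modifications of a smooth germ at $o$.

Applying Lemma 1 repeatedly gives successive infinitely near points $P_0=o,P_1,\dots$, each dominated by $R_i$ for large $i$. When $R_i$ dominates $P_j$, it is a local ring on the modification of the germ at $P_j$ that extracts the members of $\Xi(X_i)$ centered at $P_j$. Such members exist, because $R_i$ is singular.

By Theorem B, each level point $P_j\ne o$ therefore lies on a member of the finite set $\operatorname{Ch}(X_0)$. So only finitely many $P_j$ are level points. Hence the $P_j$ are eventually all free or eventually all satellite.

*The free case.* After moving the base point and renumbering, we may assume all $P_j$ are free. Choose $n\ge1$ such that no member of $\Xi(X_0)$ is centered at $P_n$. For suitable $s$, the point $P_n$ has coordinates $(t,s/t^n)$. By Lemma 3 and induction, $A_{P_n}$ dominates a point of every $X_i$. So no member of any $\Xi(X_i)$ is centered at $P_n$, a contradiction.

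*The satellite case.* Choose a satellite point $P_j$ at which no member of $\operatorname{Ch}(X_0)$ is centered. By Theorem B, if $\xi\in\Xi(X_i)$ is centered at $P_j$, then all its later point centers are satellite. Thus $\xi$ is monomial in the equations of the two components through $P_j$. For large $i$, the ring $R_i$ is therefore étale over a local ring of a normal toric surface. This contradicts (R2). ∎

## 4. Principal parts

We prove Proposition 2, for all $X$ at once, by induction on the number of level points preceding $P$. The case $P=o$ is trivial. So let $P$ lie on a satellite divisor $w$. If $w\in\Xi$, then $Y\to X$ is an isomorphism at $P$ and there is nothing to prove. Assume $w\notin\Xi$.

### Adapted coordinates

Let $O$ be the last level point before $P$, and put $A=A_O$. The points blown up from $O$ until $w$ appears are first free and then satellite. So $w$ is a monomial valuation in some coordinates $(t,s)$ of $A$. We call such coordinates *adapted*. They remain adapted when multiplied by units.

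Put $n=w(t)$ and $\omega=w(s)/n$, so $\omega\notin\mathbb Z$. A *monomial* will mean $t^is^j$ with $i,j\in\mathbb Z$. Put $y=s^n/t^{n\omega}$, and let $e$ be a monomial with $w(e)=1$. Then
$$A_P=k[[e,\,y-y(P)]],\qquad y(P)\neq0.$$
By Weierstrass preparation and $\omega\notin\mathbb Z$,

$$\text{every parameter of $A$ is a power of $e$ times a unit of $A_P$.}\tag{3}$$

Let $\Xi_{\rm in}$ consist of the members of $\Xi$ centered at $O$, and let $\Xi_{\rm out}$ be the rest. Let $X_{\rm out}$ be the modification extracting $\Xi_{\rm out}$. Its ring (2) is a subring $B_{\rm out}$ of $A$. Apply the induction hypothesis to $X_{\rm out}$ at $O$, and use (3). We obtain:

**(Out)** The module $\mathcal D(B_{\rm out})$ has finitely many generators $e^i d\pi$, with $\pi$ a parameter of $A$. Its wedge square is generated by a power of $e$ times $de\wedge dy$.

For each such $\pi$ we can arrange, in adapted coordinates depending on $\pi$, that

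$$\pi\in\{t,s\},\qquad\text{or}\qquad \pi=s+\psi(t)\ \text{ with }\ q=\operatorname{ord}\psi<\omega,\ \ q\not\equiv0.\tag{4}$$

Indeed, if $\pi$ is transversal, put $\psi=\pi(t,0)$ and replace $s$ by its unit multiple $\pi-\psi$. Delete from $\psi$ the terms with exponent $\equiv0$; this does not change $d\pi$. If now $\operatorname{ord}\psi>\omega$, then $(t,\pi)$ is adapted.

Only finitely many branches $s=0$ will be used. We choose the curvettes to miss their strict transforms on $Y$.

### Lifting principal parts

If $\Xi_{\rm in}=\emptyset$, put $U=V=0$ and go to §6. Otherwise let $B_{\rm in}$ be the ring (2) formed over $A$ from $\Xi_{\rm in}$ and its curvettes. Then
$$B\subset B_{\rm in}\subset A_P,\qquad B\cap A=B_{\rm out}.$$

For $i\ge0$ define the $A$-module $M_i=\{h\in B_{\rm in}:\operatorname{ord}_t h\ge i\}$.

**Lemma 4.** $M_i=(B\cap M_i)+t^iA$.

*Proof.* This is clear if $O=o$. Otherwise let $Y'$ be constructed like $Y$, but omitting the blowups at $O$ and above it.

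We first find an effective exceptional divisor $Z$ on $Y'$ with coefficient $i$ along $t=0$ and $H^1(\mathcal O(-Z))=0$. We use a computation sequence in the manner of Laufer. By (R3), there are arbitrarily large $Z$ with this vanishing. If $Z\neq0$, then $Z(Z+K_{Y'})=-2h^0(\mathcal O_Z)<0$. So some component $E$ of $Z$ has $(Z+K_{Y'})E\le-1$. By adjunction $(E-Z)E\ge-1$, so the vanishing also holds for $Z-E$. Descending to $0$ one component at a time, we pass through the required coefficient.

Let $C'$ be the union of the curvettes of $\Xi_{\rm in}$ on $Y'$, with equation $f'\in A$. By the vanishing, for every $j\geq1$ the map
$$H^0(\mathcal O(jC'-Z))\longrightarrow H^0(\mathcal O_{jC'}(jC'-Z))=t^if'^{-j}A/t^iA$$
is surjective. A lift $h$ of an element $h'\in M_i$ is regular along the members of $\Xi_{\rm out}$. It is regular along those of $\Xi_{\rm in}$ because $h-h'\in t^iA$. So $h\in B\cap M_i$. ∎

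Put $F=k((t))$. Let $U\subset B_{\rm in}\cap F(s)$ be the subspace of *proper fractions*, those of negative degree in $s$. It depends on the coordinates. Weierstrass division gives
$$M_i=t^iA\oplus(U\cap M_i).$$
Let $\kappa$ be the least $t$-order of an element of $U$. It is the largest integer with $B_{\rm in}=A+M_\kappa$, so it does not depend on the coordinates.

**Lemma 5.** *There is a subspace $V\subset B$ with $B=B_{\rm out}+V$ and the following properties.*

1. *For all adapted coordinates and every parameter $\pi$ of $A$, we have $d\pi\wedge\mathcal D(V)=d\pi\wedge\mathcal D(U)$.*
2. *After multiplying $s$ by a suitable unit, $\mathcal D(V)=\mathcal D(U)$.*

*Proof.* Call a subspace $W\subset M_\kappa$ *full* if $M_i=(W\cap M_i)+t^iA$ for all $i\ge\kappa$. Both $U$ and $B\cap M_\kappa$ are full.

The *leading coefficient* of $h\in M_\kappa$ is $(t^{-\kappa}h)|_{t=0}\in k((s))$. The leading coefficients form a $k[[s]]$-module strictly containing $k[[s]]$. So a full $W$ contains an element $z$ with leading coefficient $1/\sigma$, where $\sigma\in k[[s]]$ has order one. Put $z'=\sigma z-t^\kappa\in M_{\kappa+1}$.

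We claim that
$$\mathcal D(W)=\mathcal D^+,\qquad\text{where }\mathcal D^+=\mathcal D(W+M_{\kappa+1}).\tag{5}$$
Let $\mathfrak m$ be the maximal ideal of $A_P$, and put $\mathcal N=\mathcal D(W)+\mathfrak m\mathcal D^+$. By the Leibniz rule, $\mathcal D^+$ contains $z\,dt$ and all forms $h\,dg$ with $h\in M_{\kappa+1}$, $g\in A$. So it contains $t^\kappa dt=\sigma z\,dt-z'dt$. It follows that $d(t^{\kappa+2}A)\subset t\mathcal D^+$. By fullness, $dM_{\kappa+2}\subset\mathcal N$. Now, for $g\in A$,
$$t^\kappa dt=\sigma(z\,dt)-d(tz')+t\,dz'\in\mathcal N,\qquad t^{\kappa+1}dg=\sigma(tz\,dg)-t(z'dg)\in\mathcal N.$$
So $d(t^{\kappa+1}A)\subset\mathcal N$, and by fullness $dM_{\kappa+1}\subset\mathcal N$. Nakayama's lemma gives (5).

Since $M_\kappa=W+k[[s]]z+M_{\kappa+1}$, we get
$$\mathcal D(M_\kappa)=\mathcal D(W)+A_P\,z\,d\sigma=\mathcal D(W)+A_P\,d(t^\kappa).\tag{6}$$
Hence $d\pi\wedge\mathcal D(W)=d\pi\wedge\mathcal D(M_\kappa)$ for $\pi=s$ and for $\pi=t$. This argument works in arbitrary coordinates. So property 1 holds for every full $V$. Also, every full $V\subset B$ satisfies $B=B_{\rm out}+V$, because $B_{\rm in}=A+V$. It remains to obtain property 2.

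Suppose some leading coefficient has a double pole. Then a full $W$ contains $z_2$ with $z-gz_2\in M_{\kappa+1}$ for some $g\in k[[s]]$ of order one. By (5), $z_2\,dg\in\mathcal D(W)$, and hence $z\,d\sigma\in\mathcal D(W)$. By (6), $\mathcal D(W)=\mathcal D(M_\kappa)$ for every full $W$. Take $V=B\cap M_\kappa$.

Otherwise choose $z\in B\cap M_\kappa$ as above. Take the full subspace $V=kz+(B\cap M_{\kappa+1})$, and replace $s$ by $\sigma$. Then $V+M_{\kappa+1}=U+M_{\kappa+1}$, and (5) applies. ∎

## 5. Proper fractions

Fix adapted coordinates. Normalize the members of $\Xi_{\rm in}$ by $\xi(t)=1$. For rational $\gamma\ge0$, let $v_\gamma$ be the monomial valuation with $v_\gamma(t)=1$ and $v_\gamma(s)=\gamma$. Thus $w=nv_\omega$. By the choice of curvettes, each $v_\gamma$ is centered on $Y\setminus C$. So $v_\gamma\ge0$ on $B_{\rm in}$.

A *direction* is a pair $\Delta=(\gamma,c)$, with $\gamma=a/b>0$ in lowest terms and $c\in k^*$. A monic polynomial in $F[s]$ *has direction* $\Delta$ if, for some $d$, it has degree $bd$ and $v_\gamma$-initial form $(s^b-ct^a)^d$. By Hensel's lemma, the Weierstrass equation of each curvette of $\Xi_{\rm in}$ has a direction. From now on $\Delta$ ranges over these finitely many directions.

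A valuation $v$ extending $\operatorname{ord}_t$ on $F$ *lies in* $\Delta$ if $v(s^b/t^a-c)>0$. If the curvette of $\xi$ has direction $(\gamma,c)$, then $\xi$ lies in this direction or equals $v_\gamma$.

We use three standard Newton polygon facts.

* **(V1)** If $G$ has direction $\Delta$ and degree $bd$, and $v$ does not lie in $\Delta$, then $v(G)=bd\min(v(s),\gamma)$.
* **(V2)** If $v$ lies in $\Delta$, then $v(G)\ge v_\gamma(G)$ for every polynomial $G$. Equality holds if $G$ has no nonconstant factor of direction $\Delta$.
* **(V3)** If $h$ is a proper fraction whose denominator has direction $\Delta$, and $v$ does not lie in $\Delta$, then $v(h)\ge v_\gamma(h)$.

The first two follow by inspecting initial forms. The third follows from (V1), term by term in the numerator.

Let $U_\Delta\subset U$ consist of the fractions whose denominator has direction $\Delta$. Consider a proper fraction $h$ with poles only on curvettes of direction $\Delta$. By (V3), it lies in $U_\Delta$ exactly when $v_\gamma(h)\ge0$ and $\xi(h)\ge0$ for all $\xi\in\Xi_{\rm in}$ lying in $\Delta$.

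Write a nonzero $h\in U_\Delta$ as $G\Psi$. Here $\Psi$ is a quotient of polynomials of direction $\Delta$, and $G$ is a polynomial with no factor of that direction. Then $\deg\Psi=-bd$ for some $d\ge1$, which we call the *pole order* of $h$. The $v_\gamma$-initial form of $h$ has a pole of order exactly $d$ along $s^b=ct^a$.

**Lemma 6.** $U=\bigoplus_\Delta U_\Delta$.

*Proof.* Expand $0\ne h\in U$ in partial fractions, $h=\sum h_\Delta$. Choose $\Delta=(\gamma,c)$ minimizing $v_\gamma(h_\Delta)$. By (V3), the other summands have at least this $v_\gamma$-value. Their initial forms have no pole along $s^b=ct^a$, so they cannot cancel that of $h_\Delta$. The minimum is therefore $v_\gamma(h)\ge0$.

Now let $\xi$ lie in any direction $\Delta'$. By (V3), $\xi$ is nonnegative on all summands other than $h_{\Delta'}$. Hence it is nonnegative on $h_{\Delta'}$ too. ∎

Fix $\Delta$. For $d=1,2$, let $\ell_d$ be the least $v_\gamma$-value of an element of $U_\Delta$ of pole order at least $d$. The next lemma moves the zeros of such an element.

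**Lemma 7.** *For $d=1,2$ there is a quotient $\Psi_d$ of polynomials of direction $\Delta$, of degree $-bd$ and with poles only on curvettes, with the following properties.*

1. *Suppose $H\in F(s)$ has no pole of direction $\Delta$ and $v_\gamma(H\Psi_d)\ge\ell_d$. Then $\xi(H\Psi_d)\ge0$ for all $\xi\in\Xi_{\rm in}$ lying in $\Delta$.*
2. *If $0\le j<bd$ and $v_\gamma(t^is^j\Psi_d)\ge\ell_d$, then $t^is^j\Psi_d\in U_\Delta$.*
3. *Modulo its elements of $v_\gamma$-value at least $\ell_2$, the space $U_\Delta$ is spanned by the functions in part 2 with $d=1$.*

*Proof.* Take $h=G\Psi$ realizing $\ell_d$, of pole order $d'\ge d$. Put $\Psi_d=\Psi\,(s^b-ct^a)^{d'-d}$. By (V2),
$$\xi(H\Psi_d)-v_\gamma(H\Psi_d)\ \ge\ \xi(h)-v_\gamma(h)\ \ge\ -\ell_d.$$
This gives parts 1 and 2.

An element of value less than $\ell_2$ has pole order one. So its initial form is a scalar multiple of that of a function in part 2. Subtract and repeat. This ends because the values lie in $\frac1b\mathbb Z$. ∎

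Put
$$\Omega^{\log}=A_P\,d\log t\oplus A_P\,d\log s=A_P\,d\log e\oplus A_P\,dy.$$
Its submodules are closed under $e$-adically convergent sums. A *monomial form* is $\mu'\,d\log\mu$, where $\mu,\mu'$ are monomials.

Suppose now that $\gamma\ne\omega$. Define a monomial $\rho$ and an interval $I$ by
$$\rho=s^b/t^a,\ \ I=[0,b)\quad\text{if }\gamma<\omega;\qquad \rho=t^a/s^b,\ \ I=[-b,0)\quad\text{if }\gamma>\omega.$$
Then $w(\rho)>0$ and $v_\gamma(\rho)=0$.

Let $\Lambda_d$ be the set of monomials with $s$-exponent in $I$ and $v_\gamma$-value at least $\ell_d$. Distinct members of $\Lambda_d$ have distinct $v_\gamma$-values. Among the members of least $w$-value, let $m_d$ be the one of greatest $v_\gamma$-value.

Let $\Phi_d$ be a scalar multiple of $t^{ad}\Psi_d$ if $\gamma<\omega$, and of $s^{bd}\Psi_d$ if $\gamma>\omega$. For the right scalar, expansion in $A_P$ gives
$$\Phi_d=1+\sum c_\epsilon\,\epsilon .$$
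Here $\epsilon\neq1$ runs over the monomials with $v_\gamma(\epsilon)\ge0$ whose $s$-exponent is zero or has the same sign as that of $\rho$. All of them have $w(\epsilon)>0$. The part of $\Phi_1$ of $v_\gamma$-value zero is $(1-c^{\pm1}\rho)^{-1}$. So $\rho$ occurs in $\Phi_1$ with nonzero coefficient.

By Lemma 7, $U_\Delta$ contains $\Lambda_1\Phi_1$, $\Lambda_2\Phi_2$ and $\rho\Lambda_2\Phi_2$.

**Lemma 8.** *Let $\gamma\neq\omega$, and put $m=m_1$ and $z=m\Phi_1$. Then $\mathcal D(U_\Delta)$ is generated by monomial forms together with one form*
$$\theta=m\,(d\log m+\lambda\,d\rho),\qquad\lambda\in A_P^\times.\tag{7}$$
*The generator $\theta$ may be replaced by $dz$. The monomial forms include $m\,d(\mu/m)$ for all $\mu\in\Lambda_1$.*

*Proof.* Let $\mathcal T_d$ be generated by the monomial forms $m_d\,d(\mu/m_d)$, $\mu\in\Lambda_d$. By the Leibniz rule,
$$\mathcal D(\Lambda_d\Phi_d)=A_P\,d(m_d\Phi_d)+\mathcal T_d.$$
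Each $\epsilon$ can be written as $(\mu/m_d)\rho^j$, with $\mu\in\Lambda_d$, $j\ge0$ and $v_\gamma(\mu)\ge v_\gamma(m_d)$. Modulo $\mathcal T_d$, the form $m_d\,d\epsilon$ equals $j\mu\rho^{j-1}d\rho$. By the choice of $m_d$, this lies in $e\,m_dA_P\,d\rho$ unless $\epsilon=\rho$. Therefore
$$\mathcal D(\Lambda_d\Phi_d)=A_P\,m_d(d\log m_d+\lambda_d\,d\rho)+\mathcal T_d,$$
with $\lambda_d\in A_P$ and $\lambda_1$ a unit.

Both $m_2\Phi_2$ and $\rho m_2\Phi_2$ lie in $U_\Delta$, so $m_2\,d\rho\in\mathcal D(U_\Delta)$. By the last display, $\mathcal D(U_\Delta)$ contains $dm_2$. Hence it contains every $d(\mu\rho^j)$ with $\mu\in\Lambda_2$ and $j\ge0$. Each element of $U_\Delta$ of value at least $\ell_2$ expands in these monomials $\mu\rho^j$. Lemma 7(3) finishes the proof. ∎

## 6. Wedge products

Put $\varpi=d\log t\wedge d\log s$. For monomials $\mu,\mu'$ define $[\mu,\mu']\in k$ by
$$d\log\mu\wedge d\log\mu'=[\mu,\mu']\,\varpi.$$
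A module of 2-forms is *pure* if it is zero or generated by some $e^i\varpi$. A 2-form is pure if it generates a pure module. Sums of pure submodules of $A_P\varpi$ are pure.

A *tame form* is a unit times $e^i\,d\log h$, where $h\in k^*\mu\,(1+eA_P)$ for a monomial $\mu$ with $d\log\mu\ne0$. Then $d\log h-d\log\mu\in e\Omega^{\log}$. The notion does not depend on the adapted coordinates, because the $w$-initial forms of $t$ and $s$ are unique up to scalars.

A tame form has the shape required in Proposition 2(1). If $w(\mu)\not\equiv0$, then $h$ is a power of a generator of $(e)$. Otherwise $h=e^{w(\mu)}g$, where $g$ restricts on $w$ to a nonzero scalar multiple of $y^j$ with $j\not\equiv0$. Then $g-g(P)$ is a parameter and $d\log h=g^{-1}d(g-g(P))$.

Write $\mathcal D(U)=\mathcal E+\mathcal F$, where
$$\mathcal E=\sum_{\gamma\ne\omega}\mathcal D(U_\Delta),\qquad \mathcal F=\sum_{\gamma=\omega}\mathcal D(U_\Delta).$$

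**Lemma 9.** *The module $\mathcal E$ is generated by tame forms, and $\mathcal E\wedge\mathcal E$ is pure. If $\pi$ is as in (4), then $d\pi\wedge\mathcal E$ is pure.*

*Proof.* In Lemma 8, $dz$ is tame if $d\log m\ne0$, and $\theta$ is tame otherwise. This proves the first assertion.

The wedge of a monomial form with another monomial form, or with a form (7), is pure. For two forms of shape (7),
$$\theta\wedge\theta'=mm'\Big([m,m']+\lambda\rho\,[\rho,m']+\lambda'\rho'\,[m,\rho']+\lambda\lambda'\rho\rho'\,[\rho,\rho']\Big)\varpi .$$
This is pure unless
$$[m,m']=0,\qquad[\rho,m']\ne0,\qquad[m,\rho']\ne0,\qquad w(\rho)=w(\rho').\tag{8}$$
In case (8), the forms $d\log m$ and $d\log m'$ are nonzero and proportional. Consequently
$$\theta\wedge m'\,d\rho\ \text{ and }\ \theta'\wedge m\,d\rho'\ \text{ are nonzero, pure, and divide }\theta\wedge\theta'.\tag{9}$$

*The module $\mathcal E\wedge\mathcal E$.* Let $\theta,\theta'$ come from distinct directions $\Delta,\Delta'$, with corresponding functions $z,z'$. By (9), it suffices to show that $m'd\rho\in\mathcal E$ or $m\,d\rho'\in\mathcal E$.

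Say $\gamma\le\gamma'$. By (V1), for $x\in[\gamma,\gamma']$ the value $v_x(z)$ is nondecreasing in $x$, and $v_x(z')$ is nonincreasing. So $v_\gamma(z')\ge v_\gamma(z)$ or $v_{\gamma'}(z)\ge v_{\gamma'}(z')$. The rest of the argument is symmetric in the two directions, so assume the first inequality.

We claim that $z'\Phi_1$ and $z'\rho\Phi_1$ lie in $U$, where $\Phi_1$ belongs to $\Delta$. Up to scalars, these are the proper fractions $z't^a\Psi_1$ and $z's^b\Psi_1$. They have nonnegative value at each $\xi$ lying in $\Delta$, by Lemma 7(1). They have nonnegative value at the other $\xi$ and at $v_0$, by (V1). This proves the claim. Their poles have directions $\Delta$ and $\Delta'$, so they lie in $U_\Delta+U_{\Delta'}$. By the Leibniz rule $z'\Phi_1\,d\rho\in\mathcal E$, and so $m'd\rho\in\mathcal E$.

*The module $d\pi\wedge\mathcal E$.* If $\pi\in\{t,s\}$, then $d\pi$ is a monomial form and we are done. Otherwise $d\pi$ is a unit times a form $\theta'$ of shape (7), with $m'=t^q$ and $\rho'=s/t^q$. We need only treat a direction $\Delta$ satisfying (8). Then the $s$-exponent of $m$ is $\equiv0$.

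If $m\rho'\in\Lambda_1$, then $m\,d\rho'\in\mathcal E$ by Lemma 8, and (9) applies. If $\gamma<\omega$, then (8) gives $b(\omega-\gamma)=\omega-q$, so $\gamma\ge q$. Thus there are three cases.

* Suppose $\gamma>\omega$. The $s$-exponent of $m$ is not $-1$, and $v_\gamma(\rho')>0$. So $m\rho'\in\Lambda_1$.
* Suppose $q<\gamma<\omega$. One of $m\rho'$ and $m\rho'/\rho$ lies in $\Lambda_1$. The second has the same $w$-value as $m$ and greater $v_\gamma$-value, so the choice of $m$ excludes it. Hence $m\rho'\in\Lambda_1$.
* Suppose $\gamma=q$. Then $\rho=\rho'$, the monomial $m$ is a power of $t$, and $m\,dt\in\mathcal E$. Both $\Phi_1$ and $\pi/t^q$ lie in $k[[t,\rho]]$. So $d\pi\wedge m\,dt$ and $d\pi\wedge dz$ generate
$$t^qm\,(t,\chi)\;d\log t\wedge d\rho$$
for some $\chi\in k[[t,\rho]]$. The ideal $(t,\chi)$ is generated by monomials in $t$ and $\rho$, so this module is pure. We use $dz$ as a generator in place of $\theta$. ∎

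**Lemma 10.** *The module $\mathcal F$ is generated by forms $\alpha\,d\pi$, with $\alpha$ split and $\pi$ a parameter of $A_P$. The modules $\mathcal F\wedge\mathcal F$ and $\eta\wedge\mathcal F$, for $\eta$ tame, are generated by split multiples of $\varpi$. If $w\notin\operatorname{Ch}(X)$, then $\mathcal F=0$.*

*Proof.* Since $w\notin\Xi$, a direction $(\omega,c)$ occurs only if some $\xi$ is centered at the free point $y=c$ of $w$. This proves the last assertion. It also shows that $c\ne y(P)$.

Assume $\mathcal F\neq0$. Let $\ell$ be the least $w$-value on $U_\omega=\sum_{\gamma=\omega}U_\Delta$. It is attained in some direction $\Delta=(\omega,c)$. We have $\mathcal F\subset e^\ell\Omega^{\log}$.

Lemma 7 gives $z_0,z_1\in U_\Delta$ of $w$-values $\ell$ and $\ell+1$, whose quotient $\tau=z_1/z_0$ is a monomial. So $z_0\,d\tau\in\mathcal F$ and $[\tau,y]=\pm1$. For some monomial $\mu_0$ we have $z_0\in\mu_0(y-c)^{-1}(1+eA_P)$. Hence, for any monomial $\mu$,
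$$d\log\mu\wedge d\log z_0=\Big([\mu,\mu_0]-[\mu,y]\,\frac{y}{y-c}\Big)\varpi\pmod{e\varpi}.\tag{10}$$
If $[\mu,y]\neq0$, the coefficient is a function of degree one on $w$. So it has at most a simple zero at $P$, in every characteristic.

Let $\eta$ be tame, with monomial $\mu$. After rescaling, $\eta-d\log\mu\in e\Omega^{\log}$. Then $\eta\wedge\mathcal F=e^\ell\mathfrak a\,\varpi$ for an ideal $\mathfrak a$. If $[\mu,y]\ne0$, then $\mathfrak a$ contains a parameter by (10). Otherwise $[\mu,\tau]\ne0$, and the form $\eta\wedge z_0\,d\tau$ shows that $e\in\mathfrak a$. In both cases (1) applies.

By (10) with $\mu=\tau$, the form $dz_0\wedge dz_1$ is $e^{2\ell+1}\varpi$ times a unit or a parameter. So (1) applies to $\mathcal F\wedge\mathcal F$ whenever this module lies in $e^{2\ell+1}A_P\varpi$. That containment holds if $\ell\equiv0$. It also holds if $U_\omega\subset kz_0+e^{\ell+1}A_P$.

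In the remaining case $\ell\not\equiv0$, and either a second direction $(\omega,c')$ attains $\ell$, or $\ell_2=\ell_1$ for $\Delta$. Lemma 7 then gives $\tilde z\in U_\omega$ such that $\tilde z/z_0$ restricts on $w$ to $(y-c)/(y-c')$ or to $1/(y-c)$. So $dz_0\wedge d\tilde z$ is a unit times $e^{2\ell}\varpi$, and it generates $\mathcal F\wedge\mathcal F$.

Finally, put $z=z_0$ if $\ell\not\equiv0$, and $z=z_1$ otherwise. Then $z$ is a power of a generator of $(e)$. The forms $dz$ and $e^\ell dy$ are a basis of $e^\ell\Omega^{\log}$ in the first case, and of $e^\ell\Omega_{A_P}$ in the second. In each case that module contains $\mathcal F$. So $\mathcal F=A_P\,dz\oplus\mathfrak b\,dy$ for an ideal $\mathfrak b$. Since $\mathcal F\wedge\mathcal F=\mathfrak b\,dz\wedge dy$, the ideal $\mathfrak b$ is generated by split elements. ∎

### End of the proof of Proposition 2

By Lemma 5, $\mathcal D_P(X)=\mathcal D(B_{\rm out})+\mathcal D(V)$. The first summand is generated by tame forms, by (Out) and (4). The second equals $\mathcal E+\mathcal F$ in the coordinates of Lemma 5(2). Lemmas 9 and 10 give part 1.

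The module $J_P(X)$ is a sum of modules of three kinds.

* The wedge square of $\mathcal D(B_{\rm out})$. It is pure by (Out).
* The modules $e^i\,d\pi\wedge\mathcal D(V)$, one for each generator in (Out). By Lemma 5(1), each may be computed as $e^i\,d\pi\wedge(\mathcal E+\mathcal F)$ in the coordinates (4) belonging to $\pi$.
* The wedge square of $\mathcal D(V)$. It equals $(\mathcal E+\mathcal F)\wedge(\mathcal E+\mathcal F)$ in the coordinates of Lemma 5(2).

By Lemmas 9 and 10, all of these are generated by split multiples of $\varpi$. This proves part 2. If $w\notin\operatorname{Ch}(X)$, then $\mathcal F=0$ in each of these coordinate systems, so all the modules are pure. Their sum is principal, which proves part 3.

This completes the proof of Proposition 2, and hence of Theorems B and A. ∎
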